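# The absolute integral closure is almost regular in characteristic zero

Claude

*Autonomous unpublished manuscript*

## Introduction

A singular ring is often studied by mapping it to a larger ring with better homological properties. In prime characteristic the Frobenius homomorphism provides such maps. In 1969 Kunz [Kun69] proved that a reduced local ring $R$ is regular exactly when $R^{1/p}$ is flat over it. The *F-signature* $s(R)$ of Huneke and Leuschke [HL02] measures the failure of this flatness.

The singularities disappear from homological algebra if the ring is enlarged far enough. Let $R$ be a local ring of a variety of characteristic $p$, and let $R^+$ be its *absolute integral closure*, the integral closure of $R$ in an algebraic closure of its fraction field. In 1992 Hochster and Huneke [HH92] showed that $R^+$ is Cohen–Macaulay. Following work of Aberbach and Hochster [AH97], Bhatt and Scholze [BS17, §11] proved that the perfection of $R$ has finite global dimension, and deduced Kunz's theorem from this.

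In his thesis, Caminata [Cam16, §2.1.1] asked for a version of the F-signature in characteristic zero and described two approaches. The first is to reduce modulo $p$ and let $p$ grow. For klt singularities the numbers $s(R_p)$ are now known to stay away from zero [AA26], [LP26]. The second is to replace $R^{1/q}$ by a characteristic-free object that is Cohen–Macaulay and detects regularity. Caminata used reflexive symmetric powers of a syzygy module, which led him to the *symmetric signature*.

This paper follows the second approach, with $R^+$ as the replacement. In characteristic zero the trace map prevents $R^+$ from being Cohen–Macaulay when $\dim R\geq 3$. Inspired by Heitmann [Hei02], Roberts, Singh and Srinivas [RSS07] proposed to fix a valuation $v$ and to disregard the following modules.

**Definition.** An $R^+$-module is *almost zero* if each of its elements is killed by elements of arbitrarily small value.

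Our main result is that, up to such modules, $R^+$ behaves like a regular ring (Theorem 3.3).

**Theorem.** *Let $R$ be the local ring of a closed point of a complex variety of dimension $d\geq1$, and let $v$ extend a divisorial valuation centred at this point. Then $\operatorname{Tor}_i^{R^+}(M,N)$ is almost zero for all $R^+$-modules $M,N$ and all $i\geq 2d$.*

In prime characteristic this holds for all $i>d$, as for a regular ring of dimension $d$ (Remark 1.5). In characteristic zero our bound is optimal up to one (Theorem 4.2).

**Theorem.** *Let $R$ be the local ring at the vertex of a complex cone of dimension $d\geq2$, for instance affine space, and let $v$ extend the degree valuation. Then there are $R^+$-modules $M,N$ such that $\operatorname{Tor}^{R^+}_{2d-2}(M,N)$ is not almost zero.*

Thus from dimension three on, the homological dimension of $R^+$ distinguishes characteristic zero from every prime characteristic.

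Along the way we show that $R^+$ has almost versions of the two properties singled out by Caminata. It is almost Cohen–Macaulay (Corollary 2.4), and it is almost flat over $R$ exactly when $R$ is regular (Corollary 3.5). The first property was asked for in [RSS07], where graded classes of non-negative degree in $H^2_{\mathfrak m}(R)$ are treated. Kunz-type criteria involving $R^+$ were studied in [BIM19] and [Pat24], and its homological dimensions in [Asg10].

The key step is a Künneth formula (Theorem 3.2). In the limit over all alterations of $\operatorname{Spec}R$, derived global sections almost commute with tensor products, as they do on an affine scheme. The local rings of this limit are valuation rings, which gives the upper bound. The lower bound comes from the Hodge theory of ball quotients.

We do not construct a numerical signature from $R^+$, and we do not settle whether $\lim_p s(R_p)$ exists. We also leave open the vanishing of $\operatorname{Tor}_{2d-1}$.

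### Summary of the paper

Section 1 collects definitions and the results that we quote. In Section 2 we prove an almost vanishing theorem for line bundles. Section 3 contains the Künneth formula, the main theorem and its consequences. The lower bound is proved in Section 4.

## Notation

- Varieties are integral and defined over $\mathbb C$.
- Complexes are bounded above, and $H_i=H^{-i}$. Derived functors are computed with functorial resolutions.
- $R\Gamma_{\mathfrak m}$ is the tensor product with the extended Čech complex on generators of $\mathfrak m$.
- A vector bundle and its pull-backs are denoted by the same letter.

## 1. Preliminaries and definitions

The following setting is fixed throughout.

**Situation 1.1.** Let $X$ be a projective variety of dimension $d\geq1$ with function field $K$, let $x\in X$ be a closed point, and let $(R,\mathfrak m)=\mathcal O_{X,x}$. Let $R^+$ be the integral closure of $R$ in $\overline K$. Let $v:\overline K^*\to\mathbb Q$ be a valuation whose restriction to $K$ is a positive multiple of the order along a prime divisor over $X$ with centre $x$.

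### 1.1. Almost zero modules

**Definition 1.2.** An $R^+$-module $N$ is *almost zero* if for all $n\in N$ and $\varepsilon>0$ there is $g\in R^+$ with $v(g)<\varepsilon$ and $gn=0$. For $c\in R^+$ we call $N$ *$c$-small* if $cN$ is almost zero. A map of complexes is an *almost isomorphism* if its cone has almost zero cohomology.

The module $R^+/\mathfrak mR^+$ is not almost zero, because $v$ is bounded away from zero on $\mathfrak mR^+$.

**Lemma 1.3.**

1. *Almost zero modules are closed under submodules, quotients, extensions and direct sums.*
2. *Almost isomorphisms are preserved by derived tensor products.*
3. *The $c$-small modules are closed under submodules, quotients and direct sums. An extension of a $c$-small module by a $c'$-small one is $cc'$-small.*
4. *A module that is $c_n$-small for all $n$, with $v(c_n)\to0$, is almost zero.*

*Proof:* Parts 1, 3 and 4 follow from the additivity of $v$. An almost zero module $N$ is the union of its finitely generated submodules, each of which is killed by elements of arbitrarily small value. Hence every $\operatorname{Tor}_i(N,M)$ is almost zero, and 2 follows from the hyper-Tor spectral sequences. □

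**Definition 1.4.** The *almost weak dimension* $\operatorname{awd}(R^+)$ is the supremum of the $i$ such that $\operatorname{Tor}_i^{R^+}(M,N)$ is not almost zero for some $M,N$.

**Remark 1.5.** Over a perfect field of characteristic $p$ one has $\operatorname{awd}(R^+)\leq d$. Indeed, every class in $\operatorname{Tor}_i^{R^+}(M,N)$ comes from $\operatorname{Tor}_i^S(M,N)$ for a finite extension $S\subset R^+$ of $R$. By [IT21], some $c\neq0$ kills $\operatorname{Tor}^S_i$ for $i>d$. Since $S^{1/q}\cong S$, the element $c^{1/q}$ kills $\operatorname{Tor}_i^{S^{1/q}}$, and therefore kills our class.

### 1.2. The Riemann–Zariski space

A *model* is an integral scheme $Y$ that is projective, dominant and generically finite over $\operatorname{Spec}R$, together with a $K$-embedding $K(Y)\subset\overline K$. Its closed fibre $Y_{\mathfrak m}$ has dimension at most $d-1$. The models form a cofiltered system, in which the regular ones are cofinal.

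If $Z'\to Z$ is finite and surjective, then any morphism $Y\to Z$ lifts to $Z'$ on a higher model. It suffices to take a component of $Y\times_ZZ'$ dominating $Y$.

Let $(W,\mathcal O)$ be the inverse limit of all models as a locally ringed space. We use three standard facts, for which see [FK18, Chapter 0 and Appendix II.E] and [Sch92].

- **(W1)** The stalks of $\mathcal O$ are the valuation rings of $\overline K$ containing $R$. In particular $\Gamma(W,\mathcal O)=R^+$.
- **(W2)** $W$ is a spectral space of dimension $d$. On quasi-compact open sets, sheaf cohomology commutes with filtered colimits and vanishes above degree $d$.
- **(W3)** For a vector bundle $F$ on a model, $H^i(W,F)=\varinjlim_YH^i(Y,F)$. The same holds over open subsets of a model.

We write $R\Gamma(-)$ for $R\Gamma(W,-)$. By (W2), for every complex $C$ of $R^+$-modules we have
$$R\Gamma(\mathcal O)\otimes^{\mathbf L}_{R^+}C\;\cong\;R\Gamma(\mathcal O\otimes^{\mathbf L}_{R^+}C).\tag{1.1}$$

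An $\mathcal O$-module is called *almost zero* if its sections over every quasi-compact open set form an almost zero module.

**Lemma 1.6.** *If a presheaf of modules is almost zero on a basis of open sets, then its sheafification is almost zero. Almost zero sheaves are closed under subsheaves, quotients and extensions. If $\mathcal F$ is almost zero, then so are $H^i(W,\mathcal F)$ and $\mathcal Tor_i^{\mathcal O}(\mathcal F,\mathcal G)$ for every $\mathcal G$.*

*Proof:* A section of the sheafification over a quasi-compact open set is represented by finitely many sections of the presheaf, and we may multiply annihilators of these. The same argument treats quotients. Subsheaves and extensions are immediate.

The sheaf $\mathcal F$ is the filtered union of the subsheaves generated by finitely many sections over quasi-compact open sets. Each of these is killed by elements of arbitrarily small value. The last assertion now follows from (W2). □

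### 1.3. Two vanishing theorems

Let $\pi:Y\to Z$ be a projective, surjective, generically finite morphism of quasi-projective varieties of dimension $d$, with $Y$ smooth.

- **Takegoshi** [Tak95]. If $E$ is a Nakano semipositive vector bundle on $Y$, then $R^q\pi_*(\omega_Y\otimes E)=0$ for $q>0$. The case $E=\mathcal O_Y$ is due to Grauert and Riemenschneider.
- **Steenbrink** [Ste85]. Suppose that $\pi$ is an isomorphism over the complement of a closed set $\Sigma$, and that $D=\pi^{-1}(\Sigma)_{\rm red}$ is a simple normal crossing divisor. Then $R^q\pi_*\big(\Omega_Y^j(\log D)(-D)\big)=0$ for $j+q>d$.

A *log model* is a regular model $Y$ together with $0\neq h\in\mathfrak m$, such that $Y$ is finite over $\{h\neq0\}$ and $D=\operatorname{div}(h)_{\rm red}$ has simple normal crossings. We order log models by domination and by divisibility of $h$. By resolution of singularities they form a cofiltered system, cofinal among all models.

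**Corollary 1.7.**

1. *Let $Y$ be a regular model with a morphism to a smooth projective variety carrying a Nakano semipositive bundle $E$. Then $H^q_{Y_{\mathfrak m}}(Y,E^\vee)=0$ for $q\neq d$.*
2. *For a log model, $H^q_{Y_{\mathfrak m}}(Y,\Omega^1_Y(\log D))=0$ for $q\notin\{d-1,d\}$.*

*Proof:* For a vector bundle $F$, the module $H^q_{Y_{\mathfrak m}}(Y,F)$ is the Matlis dual of $H^{d-q}(Y,\omega_Y\otimes F^\vee)$. Spread $Y$ out over a neighbourhood of $x$. Then 1 is Takegoshi's theorem. For 2, note that
$$\omega_Y\otimes\Omega_Y^1(\log D)^\vee\cong\Omega_Y^{d-1}(\log D)(-D),$$
and apply Steenbrink's theorem to the Stein factorization of $Y$ over $X$. □

## 2. Almost vanishing

In this section we show that globally generated line bundles have almost no higher cohomology on $W$. We begin with $H^1$. The use of multisections of a $\mathbb P^1$-bundle to kill such classes is inspired by the work of Brenner and Stäbler on curves [BrS13].

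**Proposition 2.1.** *Let $L$ be a globally generated line bundle on a model. Then $H^1(W,L)$ is almost zero.*

*Proof:* Fix a very ample line bundle $H$ on $X$ and a section $h$ of $H$ not vanishing at $x$. We use additive notation for line bundles when convenient.

*Step 1: reduction to a projective variety.* By (W3) it suffices to treat a class on a model. Taking the closure of a graph, we extend this model to a variety $\pi:Y\to X$, projective over $X$, and extend $L$ to a globally generated bundle on $Y$. For $a\gg0$, Serre's theorems show that $H^1(Y,L+aH)$ generates $(R^1\pi_*L)_x$.

Replace $L$ by $L+aH$ and $Y$ by a resolution. It now suffices to treat a class $\eta\in H^1(Y,L)$ with $Y$ smooth and projective.

There is a constant $\lambda$, depending on $Y$, such that
$$v(s/h^a)\leq\lambda a\qquad\text{for all }0\neq s\in H^0(Y,aH).\tag{2.1}$$
To see this, pass to a birational model of $Y$ on which the centre of $v$ is a divisor, and intersect $\operatorname{div}(s)$ with the $(d-1)$-st power of an ample class.

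*Step 2: a multisection.* Let $0\to L\to E\to\mathcal O_Y\to0$ be the extension given by $\eta$. Let $P\to Y$ be the bundle of lines in $E$, with tautological sequence $0\to M\to E\to Q\to0$. The map $M\to\mathcal O_P$ vanishes along the section $\Sigma\cong Y$ on which $M=L$. Thus
$$M=\mathcal O_P(-\Sigma),\qquad M|_\Sigma=L,\qquad Q|_\Sigma=\mathcal O_\Sigma .$$
The extension splits after pull-back along $M\to\mathcal O_P$, so $\eta$ maps to zero in $H^1(P,L(\Sigma))$.

Fix an ample $A$ on $Y$ and a rational number $0<\varepsilon<1$. Choose a positive integer $N$ with
$$N\varepsilon^d(H^d)>d\,\big(A\cdot(H+L)^{d-1}\big).\tag{2.2}$$
The bundle $E$ is nef, so $Q$ is nef and relatively ample. Hence $NQ+A$ is ample. For $k\gg0$, a general $Z\in|k(NQ+A)|$ is smooth and irreducible, of degree $kN$ over $Y$. The divisor $D=\Sigma|_Z$ is isomorphic to a smooth member $C$ of $|kA|$, and $\mathcal O_Z(-D)|_D\cong L|_C$.

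*Step 3: a small annihilator.* Let $m$ be large and divisible. Asymptotic Riemann–Roch gives
$$h^0(Z,m\varepsilon H)=kN\varepsilon^d(H^d)\frac{m^d}{d!}+o(m^d).$$
Since $H$ and $L$ are globally generated,
$$h^0(mD,m\varepsilon H)\leq\sum_{j=0}^{m-1}h^0(C,m\varepsilon H+jL)\leq m\,h^0\big(C,m(H+L)\big).$$
The last term is $k\big(A\cdot(H+L)^{d-1}\big)m^d/(d-1)!+o(m^d)$. By (2.2), some $0\neq s\in H^0(Z,m\varepsilon H)$ vanishes on $mD$.

The function $f=s/h^{m\varepsilon}$ is integral over $R$. The norm of $s$ is a non-zero section of $kNm\varepsilon H$ on $Y$. By (2.1), one of the $kN$ embeddings $K(Z)\subset\overline K$ over $K(Y)$ satisfies $v(f)\leq\lambda m\varepsilon$. Fix this embedding and put $g=f^{1/m}\in R^+$, so that $v(g)\leq\lambda\varepsilon$.

On a normal model dominating $Z\times_X\operatorname{Spec}R$ and containing $g$ we have $\operatorname{div}(g)\geq D$. Multiplication by $g$ on $L$ then factors through $L(D)$, so $g\eta=0$. As $\lambda$ does not depend on $\varepsilon$, we are done. □

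To reach higher cohomology we use the following property of projective space.

**Lemma 2.2.** *There is a finite surjection $(\mathbb P^1)^N\to\mathbb P^N$ such that the pull-back of $T_{\mathbb P^N}$ has a filtration by subbundles whose quotients are globally generated line bundles.*

*Proof:* Let $V=\mathbb C^2$, and send lines $\ell_1,\dots,\ell_N\subset V$ to their product in $\operatorname{Sym}^NV$. Let $h_i$ be the hyperplane class of the $i$-th factor. Consider the subbundles
$$F_i=\ell_1\cdots\ell_i\cdot\operatorname{Sym}^{N-i}V\subset\operatorname{Sym}^NV\otimes\mathcal O,\qquad 0\le i\le N .$$
We have
$$F_{i-1}/F_i\cong\ell_1\otimes\dots\otimes\ell_{i-1}\otimes(V/\ell_i)^{\otimes(N-i+1)}.$$
The pull-back of $T_{\mathbb P^N}$ is $(F_0/F_N)\otimes F_N^{-1}$. Its graded pieces therefore have the classes $(N-i+2)h_i+\sum_{j>i}h_j$, which are globally generated. □

**Theorem 2.3.** *Let $L$ be a globally generated line bundle on a model. Then $H^i(W,L)$ is almost zero for $i>0$. In particular, $R^+\to R\Gamma(\mathcal O)$ is an almost isomorphism.*

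*Proof:* We use induction on $i$, for all $L$ at once, starting from Proposition 2.1. Let $i\geq2$ and let $\eta\in H^i(Y,L)$ for a model $Y$. Choose a very ample $A$ with $H^i(Y,L\otimes A)=0$, and a corresponding morphism $\varphi:Y\to\mathbb P^N$. The Euler sequence
$$0\to L\to(L\otimes A)^{N+1}\to L\otimes\varphi^*T_{\mathbb P^N}\to0$$
shows that $\eta$ comes from $H^{i-1}(Y,L\otimes\varphi^*T_{\mathbb P^N})$.

On a higher model $\varphi$ lifts to $(\mathbb P^1)^N$. By Lemma 2.2 and induction, $H^{i-1}(W,L\otimes\varphi^*T_{\mathbb P^N})$ is almost zero. Its image in $H^i(W,L)$ contains $\eta$. □

**Corollary 2.4.** *$H^i_{\mathfrak m}(R^+)$ is almost zero for $i<d$.*

*Proof:* By Theorem 2.3, this module is almost isomorphic to $\varinjlim_YH^i_{Y_{\mathfrak m}}(Y,\mathcal O_Y)$, which vanishes by Corollary 1.7. □

## 3. The almost weak dimension

The idea of this section is that a high root of a line bundle is nearly trivial, and that a bounded number of powers of this root suffices to resolve the bundle.

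**Lemma 3.1.** *Let $L$ be a very ample line bundle on a model $Y$. There is $0\neq c\in R$ with the following property. For all $k\geq1$ and $n\geq d$, there is an exact sequence of vector bundles on a higher model*
$$0\to P_{d-1}\to\dots\to P_0\to L^k\to0\tag{3.1}$$
*such that multiplication by $c^{d/n}$ on each $P_j$ factors through a trivial bundle.*

*Proof:* Put $r=d-1$. Since $\dim Y_{\mathfrak m}\leq r$, the bundle $L$ is generated by non-zero sections $s_0,\dots,s_r$. They define a morphism $Y\to\mathbb P^r$. The sheaf $L/\mathcal O_Ys_0$ is torsion over $R$, so there is $c\neq0$ with $cL\subset\mathcal O_Ys_0$.

Pass to a normal model containing $c^{1/n}$, on which our morphism lifts along the $n$-th power map of $\mathbb P^r$. We obtain a line bundle $L_n$ with $L_n^n=L$, and a section $t$ with $t^n=s_0$. By normality $c^{1/n}L_n\subset\mathcal Ot$. Hence for $0\leq j\leq r$, multiplication by $c^{d/n}$ on $L_n^j$ factors through $\mathcal O$.

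The $(kn-r)$-th power of the irrelevant ideal of $\mathbb P^r$ has a linear resolution of length $r$. Sheafifying and twisting gives
$$0\to\mathcal O^{b_r}\to\mathcal O(1)^{b_{r-1}}\to\dots\to\mathcal O(r)^{b_0}\to\mathcal O(kn)\to0 .$$
Its pull-back along the lifted morphism is (3.1). □

**Theorem 3.2** (Künneth formula). *Let $F$ be a vector bundle on a model $Y$, and let $\mathcal G$ be any $\mathcal O$-module on $W$. Then the cup product*
$$R\Gamma(F)\otimes^{\mathbf L}_{R^+}R\Gamma(\mathcal G)\longrightarrow R\Gamma(F\otimes\mathcal G)$$
*is an almost isomorphism.*

*Proof:* Let $\Phi(F)$ be the cone. It is an exact $R^+$-linear functor of $F$, defined also for perfect complexes. By Theorem 2.3, $\Phi(\mathcal O)$ has almost zero cohomology.

Let $L$ be very ample on $Y$, and consider (3.1). The cohomology of $\Phi(P_j)$ is $c^{d/n}$-small, so that of $\Phi(L^k)$ is $c^{d^2/n}$-small. Letting $n$ grow proves the theorem for $F=L^k$ with $k\geq1$.

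For general $F$, dualize a resolution of $F^\vee$ by sums of negative powers of $L$. This gives an exact sequence of vector bundles
$$0\to F\to P^0\to\dots\to P^d\to F'\to0,$$
where each $P^j$ is a sum of positive powers of $L$. Its class lies in $H^{d+1}(Y,F'^\vee\otimes F)=0$. So $F$ is a direct summand of $P^\bullet$ in the derived category, and the theorem follows. □

**Theorem 3.3.** *In Situation 1.1 we have $\operatorname{awd}(R^+)\leq2d-1$.*

*Proof:* Let $M$ and $N$ be $R^+$-modules.

*Step 1: if $L$ is very ample on a model and $k\geq1$, then $H_i\big(R\Gamma(L^k)\otimes^{\mathbf L}M\big)$ is almost zero for $i\geq d$.*

Consider (3.1). Multiplication by $c^{d/n}$ on $R\Gamma(P_j)\otimes^{\mathbf L}M$ factors through a sum of copies of $R\Gamma(\mathcal O)\otimes^{\mathbf L}M$. The latter complex is almost isomorphic to $M$. Hence $H_i\big(R\Gamma(P_j)\otimes^{\mathbf L}M\big)$ is $c^{d/n}$-small for $i>0$. Since (3.1) has length $d-1$, the module in question is $c^{d^2/n}$-small for every $n\ge d$.

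*Step 2: the homology sheaves of $\mathcal M=\mathcal O\otimes^{\mathbf L}_{R^+}M$ are almost zero in degrees $\geq d$.*

A basis of $W$ is given by the sets $U=\{s\neq0\}$, where $s$ is a section of a very ample bundle $L$ on some model. By (W3),
$$R\Gamma(U,\mathcal O)=\varinjlim_kR\Gamma(L^k),$$
with transition maps given by $s$. By Theorem 2.3, this complex is almost isomorphic to $\mathcal O(U)$. By Step 1, $\operatorname{Tor}_i^{R^+}(\mathcal O(U),M)$ is then almost zero for $i\geq d$. These modules sheafify to $\mathcal H_i(\mathcal M)$, so Lemma 1.6 applies.

*Step 3: conclusion.* Let $\mathcal M'$ be the canonical truncation of $\mathcal M$ to homological degrees $\leq d-1$. Define $\mathcal N$ and $\mathcal N'$ in the same way from $N$. By Step 2 and Lemma 1.6, the cone of
$$\mathcal M\otimes^{\mathbf L}_{\mathcal O}\mathcal N\to\mathcal M'\otimes^{\mathbf L}_{\mathcal O}\mathcal N'$$
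has almost zero homology sheaves. Using (1.1), Theorem 2.3 and the finite cohomological dimension of $W$, we obtain an almost isomorphism
$$M\otimes^{\mathbf L}_{R^+}N\longrightarrow R\Gamma\big(\mathcal M'\otimes^{\mathbf L}_{\mathcal O}\mathcal N'\big).$$

The stalks of $\mathcal O$ are valuation rings, which have weak dimension at most one. So $\mathcal M'\otimes^{\mathbf L}_{\mathcal O}\mathcal N'$ has no homology in degrees above $2(d-1)+1$. The same is true of its derived global sections. □

Since Tor commutes with filtered colimits, the theorem has the following consequence for Noetherian rings.

**Corollary 3.4.** *Let $M,N$ be finitely generated $R$-modules, let $i\geq2d$ and let $\varepsilon>0$. Then there are a finite extension $S\subset R^+$ of $R$ and $g\in S$ with $v(g)<\varepsilon$, such that $g$ kills the image of*
$$\operatorname{Tor}_i^R(M,N)\to\operatorname{Tor}_i^S(M\otimes_RS,N\otimes_RS).$$

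We now deduce Kunz's theorem. The last implication follows the argument of [BS17, §11].

**Corollary 3.5.** *The following are equivalent.*

1. *$R$ is regular.*
2. *$\operatorname{Tor}_i^R(M,R^+)$ is almost zero for all $R$-modules $M$ and all $i>0$.*
3. *$\operatorname{Tor}_i^R(R/\mathfrak m,R^+)$ is almost zero for all $i>0$.*

*Proof:* Suppose that $R$ is regular, and let $Y$ be a regular model. Duality and Grauert–Riemenschneider vanishing give
$$R\Gamma(Y,\mathcal O_Y)\cong R\operatorname{Hom}_R(H^0(Y,\omega_Y),R).$$
This is a finite complex of free modules in non-negative cohomological degrees. So $H_i\big(M\otimes_R^{\mathbf L}R\Gamma(Y,\mathcal O_Y)\big)=0$ for $i>0$. Passing to the limit and using Theorem 2.3 gives 2, which contains 3.

Assume 3. Let $F_\bullet$ be the minimal free resolution of $R/\mathfrak m$, and put $Q=R^+/\mathfrak mR^+$. Then $F_\bullet\otimes_RR^+\to Q$ is an almost isomorphism, hence so is $F_\bullet\otimes_RQ\to Q\otimes^{\mathbf L}_{R^+}Q$. The source has zero differential. By Theorem 3.3, $F_{2d}\otimes_RQ$ is almost zero. As $Q$ is not almost zero, $F_{2d}=0$ and $R$ is regular. □

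## 4. Cones over ball quotients

For the lower bound we construct two sheaves on $W$, of depths $d$ and at least $d-1$, whose tensor product has depth one. The Künneth formula turns this drop of depth into a high Tor.

**Lemma 4.1.** *For every $n\geq1$ there is a smooth projective variety $B$ of dimension $n$ with $\Omega^1_B\cong L\otimes E$, where $L$ is an ample line bundle and $E$ is Nakano semipositive.*

*Proof:* Let $\Gamma\subset\operatorname{SU}(n,1)$ be a torsion-free cocompact lattice [Bor63]. Let $B$ be the quotient by $\Gamma$ of the ball of negative lines in $\mathbb C^{n,1}$. It carries a flat bundle $\mathcal V$ of rank $n+1$ with a tautological line subbundle $L$, and $T_B=\mathcal Hom(L,\mathcal V/L)$. Put $E=(\mathcal V/L)^\vee$.

The bundles $L\subset\mathcal V$ and $E\subset\mathcal V^\vee$ are the top Hodge bundles of polarized complex variations of Hodge structure of weight one. By Griffiths' curvature formula [Gri70], their Nakano forms are $u\mapsto|\theta(u)|^2$, where $\theta$ is the Kodaira–Spencer map. So both are Nakano semipositive. For $L$, the map $\theta:T_B\otimes L\to\mathcal V/L$ is bijective. Hence $L$ is positive, and it is ample by Kodaira's theorem. □

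**Theorem 4.2.** *Let $S$ be a finitely generated $\mathbb N$-graded domain of dimension $d\geq2$ with $S_0=\mathbb C$. Let $R$ be its localization at $S_+$, and let $v$ extend the valuation given by the lowest degree of a homogeneous component. Then*
$$2d-2\leq\operatorname{awd}(R^+)\leq2d-1 .$$

*Proof:* The upper bound is Theorem 3.3.

*Step 1: choice of the cone.* Let $y_1,\dots,y_d$ be homogeneous parameters of equal degree. Then $R$ is finite over $A=\mathbb C[y]_{(y)}$, so $R^+=A^+$. Moreover, $v$ extends a multiple of the order valuation of $A$, and all such extensions are Galois conjugate. Up to isomorphism and scaling, the pair $(R^+,v)$ therefore depends only on $d$.

So we may take $S=\bigoplus_mH^0(B,L^m)$, with $B$, $L$ and $E$ as in Lemma 4.1 for $n=d-1$. The total space of $L^{-1}$ gives a regular model $Y_0$ with a morphism to $B$. Its closed fibre is supported on the zero section $B_0$. The tautological section $z\in H^0(Y_0,L^{-1})$ has divisor $B_0$, and $v$ extends $\operatorname{ord}_{B_0}$.

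*Step 2: two sheaves of high depth.* On $W$ consider $E^\vee$ and
$$\Omega=\varinjlim\Omega^1_Y(\log D),$$
the colimit of the pull-backs over all log models. Put
$$C_1=R\Gamma_{\mathfrak m}R\Gamma(E^\vee),\qquad C_2=R\Gamma_{\mathfrak m}R\Gamma(\Omega).$$
By (W2), (W3) and Corollary 1.7, the complex $C_1$ has cohomology only in degree $d$, and $C_2$ only in degrees $d-1$ and $d$. Theorem 3.2 gives an almost isomorphism
$$C_1\otimes^{\mathbf L}_{R^+}C_2\longrightarrow C_3:=R\Gamma_{\mathfrak m}R\Gamma(E^\vee\otimes\Omega).\tag{4.1}$$

*Step 3: $H^1(C_3)$ is not almost zero.* The isomorphism $\Omega^1_B\cong L\otimes E$ defines a nowhere vanishing section $\iota$ of $L^{-1}\otimes E^\vee\otimes\Omega^1_B$. Thus $\iota/z$ is a section of $E^\vee\otimes\Omega^1_B$ on $Y_0\setminus B_0$. It defines a class $\xi\in H^1(C_3)$.

Suppose that $g\xi=0$. Then $g\iota/z$ extends to a regular section of $E^\vee\otimes\Omega_Y^1(\log D)$ on some log model $Y$ dominating $Y_0$. We may assume that the centre of $v$ on $Y$ is a divisor $B'$, which is then a component of $D$.

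The map $B'\to B$ is dominant and generically finite. It is generically étale, because the characteristic is zero. At the generic point of $B'$, the map
$$\Omega^1_B|_{B'}\to\Omega^1_{B'}\subset\Omega^1_Y(\log D)|_{B'}$$
is therefore injective. So $\iota$ does not vanish there, and the regularity of $g\iota/z$ forces $v(g)\geq1$. This proves the claim.

*Step 4: conclusion.* By (4.1), $H^1(C_1\otimes^{\mathbf L}C_2)$ is not almost zero. By Step 2, it is an extension of subquotients of
$$\operatorname{Tor}^{R^+}_{2d-2}\big(H^d(C_1),H^{d-1}(C_2)\big)\quad\text{and}\quad\operatorname{Tor}^{R^+}_{2d-1}\big(H^d(C_1),H^d(C_2)\big).$$
One of these is not almost zero. In the second case, replacing $H^d(C_2)$ by a first syzygy gives a $\operatorname{Tor}_{2d-2}$ that is not almost zero. □

**Remark 4.3.** Over a regular local ring, maximal Cohen–Macaulay modules are free. For $d\geq3$ the almost version of this fails over the ring $R^+$ of Theorem 4.2. Indeed, let $\operatorname{Tor}_{2d-2}(M,N)$ be not almost zero, and let $M'$ be a $d$-th syzygy of $M$. By Corollary 2.4, $H^i_{\mathfrak m}(M')$ is almost zero for $i<d$. However, $\operatorname{Tor}_{d-2}(M',N)$ is not almost zero.

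**Question 4.4.** Is $\operatorname{awd}(R^+)=2d-2$ whenever $d\geq2$?
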